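\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{The moduli space of stable maps\\ into an almost complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{PARA}{}[section]
\newtheorem{theorem}[PARA]{Theorem}
\newtheorem{corollary}[PARA]{Corollary}
\newtheorem{lemma}[PARA]{Lemma}
\newtheorem{definition}[PARA]{Definition}
\newtheorem{example}[PARA]{Example}
\newcommand{\para}{\begin{PARA}\rm}
\newcommand{\arap}{\end{PARA}}
\newcommand{\dfn}{\begin{definition}\rm}
\newcommand{\nfd}{\end{definition}}
\newcommand{\xmpl}{\begin{example}\rm}
\newcommand{\lpmx}{\end{example}}
\newcommand{\jdef}[1]{{\bf #1}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
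\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cMbar}{\overline{\mathcal{M}}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sL}{\mathsf{l}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\Nij}{\mathrm{Nij}}
\newcommand{\im}{\mathrm{im}\,}
\newcommand{\INT}{\mathrm{int}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}
\maketitle

\section{Introduction}

This paper continues the study of stable maps begun by Robbin, Ruan, and
Salamon in~\cite{RRS}. They proved that a regular stable map into a complex
manifold has a universal unfolding, and concluded that these maps form a
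complex orbifold. Here the target is any almost complex manifold and the
stable map need not be regular. The problem is to understand how a
$J$-holomorphic map on the annulus $xy=z$ depends on $z$ as $z\to0$.
In the integrable case the dependence is holomorphic, and \cite[\S9]{RRS}
asks whether it is smooth in general. We show that it is given by a smooth
function of the two variables
$$
z\qquad\mbox{and}\qquad \ell(z):=z\log|z|,
$$
and that the second variable is needed for every nonintegrable~$J$.

The logarithm is already visible in a simple example. Give $\C^3$ the almost
complex structure whose holomorphic curves are the solutions of
$$
\p_{\bar x}v_1=\p_{\bar x}v_2=0,\qquad
\p_{\bar x}v_3+\bar v_1\,\overline{\p_xv_2}=0.
$$
If $v_1=x$ and $v_2=z/x$ on the annulus $|z|\le|x|\le1$, then
$v_3-2\bar z\log|x|$ is holomorphic. So the mean values of $v_3$ on the two
boundary circles differ by $2\bar z\log|z|$. In general the coefficient of
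this term is the Nijenhuis tensor evaluated on the two branches at the node.

The results are stated in Section~\ref{sec:unfolding}. Every stable map has a
universal unfolding which is smooth in the $z_i$ and $\ell(z_i)$, where the
$z_i$ are the usual smoothing parameters of the nodes
(Theorem~\ref{thm:exists}). The regular stable maps form a canonical orbifold
of this class (Corollary~\ref{cor:orbifold}). The class is optimal. If the
Nijenhuis tensor does not vanish on the branches at a node, then $\ell(z)$ can
be recovered smoothly from $z$ and the map, no smoothing of the node converges
faster than $|\ell(z)|$, and no $C^2$ family smooths the node at all
(Theorem~\ref{thm:optimal}). In the regular case this is the only obstruction
to a $C^1$ universal unfolding (Theorem~\ref{thm:C1}). The question
of~\cite{RRS} is answered in Corollary~\ref{cor:question}.

That regular stable maps form a topological orbifold is the content of the
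classical gluing theorem; see \cite{FO,PardonVFC}. Swaminathan~\cite{Sw}
characterized this structure, together with a relative smooth structure, by a
universal property. Differentiability across the nodal strata has been
obtained by reparametrizing $z$, by Hofer, Wysocki, and Zehnder~\cite{HWZ},
by Fukaya, Oh, Ohta, and Ono~\cite{FOOO}, and by Castellano~\cite{Ca}; see
also~\cite{LS}. The strongest result we know in the parameter $z$ itself is
due to Parker~\cite{Parker}. It says that the functions involved differ from
their values at $z=0$ by $O(|z|^\delta)$ for every $\delta<1$, and that this
persists under $z\p_z$ and $\bar z\p_{\bar z}$. Related frameworks are
described by Joyce~\cite{Joyce} and Pardon~\cite{PardonRep}. Our theorem
replaces Parker's estimate by the sharp one and by a complete expansion, in
which the terms are $z^a\bar z^{b}\log^j|z|$ with $j\le a+b$. The
introduction to~\cite{FOOO} suggests that smoothness in $z$ is likely to fail
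for nonintegrable~$J$. Theorem~\ref{thm:optimal} confirms this for the
universal family.

We use the Hardy decompositions of~\cite{RS,RRS} to reduce everything to a
single node. There we solve the Cauchy--Riemann equation to infinite order and
then remove the flat error. This scheme is familiar from~\cite{Melrose}, and
the logarithms arise from resonances as they do in Dulac's expansion at a
saddle point~\cite{Il}. The bound on the powers of the logarithm comes from
Lemma~\ref{le:exact}. Once the node is understood, we treat $\ell(z_i)$ as an
independent variable and the ordinary implicit function theorem finishes the
proof. Domains are stabilized by transverse slices as in~\cite{FO,PardonVFC}.

As in~\cite{RRS}, the integers $\sg$, $\sn$, $\sk$ are the arithmetic genus and
the numbers of marked points and nodes, $2\sm$ is the real dimension of the
target, and $\sd$ is a homology class. The closed unit disk is $\D$. We fix an
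integer $r\ge2$ and put $s:=r-1/2$. The letter $c$ denotes positive constants.

\section{Stable maps}\label{sec:stable}

\para\label{stable}
Let $(M,J)$ be a smooth almost complex manifold without boundary. A
\jdef{holomorphic configuration} $(\Sigma,s_*,\nu,j,v)$ consists of a closed
marked nodal Riemann surface with connected quotient $\Sigma/\nu$ and a
$J$-holomorphic map $v:\Sigma/\nu\to M$. It is a \jdef{stable map} if its
automorphism group is finite, and it is \jdef{regular} if
$$
\Omega^{0,1}(\Sigma,v^*TM)=\im D_v+dv\cdot\Omega^{0,1}(\Sigma,T\Sigma).
$$
Here $D_v$ is the linearized Cauchy--Riemann operator on the vector fields
along $v$ that agree at equivalent nodal points. These are the definitions
of~\cite[\S2]{RRS}. We write $\cMbar_{\sg,\sn,\sd}(M,J)$ for the set of
isomorphism classes of stable maps of type $(\sg,\sn,\sd)$.
\arap

\para\label{nij}
The Nijenhuis tensor
$$
\Nij(\alpha,\beta):=[J\alpha,J\beta]-J[J\alpha,\beta]-J[\alpha,J\beta]-[\alpha,\beta]
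$$
is complex antilinear in each argument. At a node of a holomorphic
configuration let $\alpha,\beta$ be the images under $dv$ of nonzero tangent
vectors to the two branches. We call the node \jdef{logarithmic} if
$\Nij(\alpha,\beta)\ne0$.
\arap

\para\label{diffspace}
A \jdef{differential space}~\cite{Si} is a topological space with a sheaf of
continuous real functions, called \jdef{admissible}, which contains the
constants and is closed under composition with smooth functions of finitely
many variables. A continuous map is admissible if it pulls back admissible
functions to admissible functions. Smooth manifolds are differential spaces.
Subsets and products carry the sheaves generated by the restrictions and
pullbacks of admissible functions. If $Z$ is a compact manifold and
$H:B\times Z\to M$ is admissible, a partition of unity on $Z$ shows that
$b\mapsto H(b,\cdot)$ is locally a smooth function of finitely many admissible
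functions on $B$, with values in any Sobolev space of maps.
\arap

\para\label{ell}
Let $\ell(z):=z\log|z|$ and $\ell(0):=0$. Denote by $\C^\sk_\ell\times\R^d$ the
space $\C^\sk\times\R^d$ whose admissible functions are locally of the form
$$
F(z_1,\dots,z_\sk,\ell(z_1),\dots,\ell(z_\sk),\xi),\qquad F\mbox{ smooth}.
$$
An \jdef{$\ell$-manifold} is a differential space locally isomorphic to such a
model. Its admissible functions have modulus of continuity
$\delta\log(1/\delta)$ in every chart, and so are H\"older continuous with
every exponent less than one.

Let $\pi:P\to A$ be a holomorphic nodal family in the sense of~\cite{RS}. Near
a critical point there are coordinates in which $\pi(x,y,t)=(xy,t)$, and
$z=xy$ is the \jdef{smoothing parameter} of the node. Give $A$ the sheaf
generated by the smooth functions and the $\ell(z)$. Give $P$ the sheaf
generated by the smooth functions, the pullbacks from $A$, and $\ell(x)$,
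$\ell(y)$. Under a holomorphic morphism of nodal families $x$, $y$, $z$ are
multiplied by nowhere vanishing holomorphic functions $u$, up to interchanging
$x$ and $y$. Since
\begin{equation}\label{eq:ell}
\ell(uz)=u\,\ell(z)+uz\log|u|,\qquad \ell(xy)=y\,\ell(x)+x\,\ell(y),
\end{equation}
the sheaves are independent of the coordinates and all holomorphic morphisms
are admissible.
\arap

\section{Unfoldings of stable maps}\label{sec:unfolding}

\para\label{family}
Let $B$ be a topological space. A \jdef{continuous family of maps}
$(Q\to B,S_*,H)$ is given, locally over $B$, by a holomorphic marked nodal
family $(P\to A,R_*)$, a continuous map $f:B\to A$ with
$(Q,S_*)=f^*(P,R_*)$, and a continuous map $H:Q\to M$ which is
$J$-holomorphic on each fiber. The family is \jdef{$\ell$-smooth} if $B$ is a
differential space and $f$ and $H$ are admissible, where $Q\subset B\times P$
has the induced sheaf. A \jdef{fiber isomorphism} is an isomorphism of marked
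nodal curves which intertwines the maps to $M$. A \jdef{morphism} is a pair of
continuous maps $\phi:B'\to B$, $\Phi:Q'\to Q$ such that $\Phi$ covers $\phi$
and restricts to a fiber isomorphism on each fiber. An \jdef{unfolding} is a
family with a base point.
\arap

\dfn\label{def:univ}
An $\ell$-smooth unfolding $(Q\to B,S_*,H,b_0)$ is \jdef{universal} if, for
every continuous unfolding $(Q'\to B',S'_*,H',b_0')$, every fiber isomorphism
$Q'_{b_0'}\to Q_{b_0}$ extends to a unique germ of a morphism, and this
morphism is admissible whenever the second unfolding is $\ell$-smooth.
\nfd

\begin{theorem}\label{thm:exists}
A holomorphic configuration has a universal unfolding if and only if it is
stable. For a stable map of type $(\sg,\sn,\sd)$ with $\sk$ nodes the unfolding
can be chosen as follows.
\begin{description}
\item[(i)]
There are real vector spaces $K$ and $C$ with
$$
2\sk+\dim K-\dim C=2(\sm-3)(1-\sg)+2\langle c_1(TM),\sd\rangle+2\sn,
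$$
an open neighborhood $U$ of $0$ in $\C^\sk_\ell\times K$, and an admissible map
$\kappa:U\to C$ such that $B=\kappa^{-1}(0)$. The coordinates
$z_1,\dots,z_\sk$ are the smoothing parameters of the nodes.
\item[(ii)]
The unfolding is universal at every point of $B$.
\item[(iii)]
$C=0$ if and only if the stable map is regular. In this case every fiber is
regular and $B$ and $Q$ are $\ell$-manifolds.
\end{description}
\end{theorem}

\begin{proof}
An unstable configuration has a nontrivial one parameter group of
automorphisms. This gives two different morphisms from the constant family
over $\R$ to any unfolding, and they agree on the central fiber. So no
unfolding is universal. The rest is proved in Section~\ref{sec:proof}.
\end{proof}

\para\label{groupoid}
A \jdef{universal family} of type $(\sg,\sn,\sd)$ is a countable disjoint union
of unfoldings as in Theorem~\ref{thm:exists} in which every stable map of this
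type occurs as a fiber. Let $\Gamma$ be the groupoid of fiber isomorphisms
$Q_b\to Q_{b'}$. By universality each arrow extends to a local isomorphism of
the family. These extensions make $\Gamma$ a differential space for which the
source and target maps are local isomorphisms and all structure maps are
admissible. Thus $(B,\Gamma)$ is an \'etale groupoid with orbit space
$\cMbar_{\sg,\sn,\sd}(M,J)$. It is independent of the universal family up to
equivalence, because the union of two universal families is another one.
\arap

\begin{theorem}\label{thm:proper}
Universal families exist, and the groupoid $(B,\Gamma)$ is proper.
\end{theorem}

\begin{corollary}\label{cor:orbifold}
For every almost complex manifold $(M,J)$ the regular stable maps form an open
subset of $\cMbar_{\sg,\sn,\sd}(M,J)$. It is canonically an orbifold in the
category of $\ell$-manifolds, of real dimension
$$
2(\sm-3)(1-\sg)+2\langle c_1(TM),\sd\rangle+2\sn.
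$$
\end{corollary}

\begin{theorem}\label{thm:optimal}
Let $(Q\to B,S_*,H,b_0)$ be any continuous unfolding whose central fiber has a
logarithmic node, with nodal coordinates $x,y$ and smoothing parameter
$z:B\to\C$. There is a pair of annuli
$$
Z=\{c_0\le|x|\le c_0'\}\sqcup\{c_0\le|y|\le c_0'\},\qquad 0<c_0<c_0',
$$
such that the following holds near $b_0$. Here $H_b:Z\to M$ is the restriction
of $H$ to the fiber over $b$.
\begin{description}
\item[(i)]
If $B$ is a differential space for which $z$ and $H:B\times Z\to M$ are
admissible, then $\ell(z)$ is admissible.
\item[(ii)]
$|\ell(z(b))|\le c\,\sup_Z\mathrm{dist}(H_b,H_{b_0})$.
\item[(iii)]
If near the node $H$ is the restriction of a map of $(b,x,y)$ whose derivatives
in $(x,y)$ up to order two are continuous, then $z\equiv0$.
\end{description}
\end{theorem}

By~(i) the functions $\ell(z_i)$ cannot be omitted from the sheaf. By~(ii) the
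map $H$ is not Lipschitz for any $C^1$ structure on the base in which $z$ is a
submersion, and the modulus of continuity in~\ref{ell} is the best possible.

In the regular case the base has coordinates $(z,\xi)\in\C^\sk\times K$. On $Q$
we use these together with a fiber coordinate, and near the $i$th node we
replace $z_i$ by $(x_i,y_i)$.

\begin{theorem}\label{thm:C1}
For the universal unfolding of a regular stable map the following are
equivalent, after shrinking $B$.
\begin{description}
\item[(i)] No fiber has a logarithmic node.
\item[(ii)] $f$ and $H$ are $C^1$ in these coordinates.
\item[(iii)] $H$ is locally Lipschitz in these coordinates.
\end{description}
\end{theorem}

\xmpl
Let $J$ be an almost complex structure on $\C P^2$ tamed by the Fubini--Study
form. Through each point there are two embedded $J$-holomorphic lines meeting
transversally~\cite{Gromov}. Their union is a regular stable map, since on a
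line the tangential and normal parts of $D_v$ remain onto when restricted to
sections vanishing at a point~\cite{HLS}. In complex dimension two a nonzero
Nijenhuis tensor is nonzero on every complex basis. So unless $J$ is
integrable there is a regular nodal conic which no $C^2$ family of conics can
smooth.
\lpmx

\section{The standard node}\label{sec:node}

\para\label{node}
For $|z|<1/8$ let $N_z:=\{(x,y)\in\D^2\,|\,xy=z\}$, and put
$$
N:=\{(x,y)\in\INT(\D)^2\,|\,|xy|<1/8\},\qquad
\lambda:=xy\log|x|,\qquad\mu:=xy\log|y|.
$$
Thus $\lambda+\mu=\ell(z)$. A map $v:N_z\to\C^\sm$ of class $H^r$ has boundary
values $\xi,\eta\in H^s(S^1,\C^\sm)$, as functions of $x$ on $|x|=1$ and of $y$
on $|y|=1$. (For $z=0$ we require that $v$ be continuous and of class $H^r$ on
each disk.) Split them into their positive, zero, and negative Fourier modes
and define
$$
\Pi v:=\left(\tfrac12(\xi_0+\eta_0),\xi_+,\eta_+\right),\qquad
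\Pi^\perp v:=\left(\tfrac12(\xi_0-\eta_0),\xi_-,\eta_-\right).
$$
Denote the target Hilbert spaces by $\cH$ and $\cH^\perp$. Let $J$ be an almost
complex structure near $0\in\C^\sm$ with $J(0)=i$.
\arap

\begin{theorem}\label{thm:node}
For every small $\eps>0$ there is an open ball $\cU\subset\cH$ about $0$ with
the following properties.
\begin{description}
\item[(i)]
For $|z|<1/8$ and $h\in\cU$ there is exactly one $J$-holomorphic map
$v_{z,h}:N_z\to\C^\sm$ of class $H^r$ with $\sup|v_{z,h}|<\eps$ and
$\Pi v_{z,h}=h$. It is jointly continuous in $(x,y,h)$.
\item[(ii)]
There are smooth maps $F:N\times\C^2\times\cU\to\C^\sm$ and
$G:\{|z|<1/8\}\times\C\times\cU\to\cH^\perp$ such that
$$
v_{xy,h}(x,y)=F(x,y,\lambda,\mu,h),\qquad
\Pi^\perp v_{z,h}=G(z,\ell(z),h).
$$
\item[(iii)]
Let $\alpha,\beta$ be the derivatives of $v_{0,h}$ at the node along the real
$x$- and $y$-axes. For $\gamma\in\C$ put
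$$
u^1_\gamma(x):=\p_\mu F(x,0,0,0,h)\gamma,\qquad
u^2_\gamma(y):=\p_\lambda F(0,y,0,0,h)\gamma,
$$
the derivatives being real linear maps. Then
\begin{equation}\label{eq:jump}
u^2_\gamma(0)-u^1_\gamma(0)=\tfrac12\Nij(\gamma\alpha,\beta).
\end{equation}
\item[(iv)]
Write $\zeta$ for the second argument of $G$. If $\Nij(\alpha,\beta)=0$, then
$u^1_\gamma$, $u^2_\gamma$, and $\p_\zeta G(0,0,h)$ vanish. Otherwise
$\p_\zeta G(0,0,h)$ is injective.
\end{description}
\end{theorem}

Let $\cN$ be the set of triples $(z,\xi,\eta)$ such that $\xi,\eta$ are the
boundary values of a $J$-holomorphic map from $N_z$ to the open $\eps$-ball.
This ball is diffeomorphic to $\R^{2\sm}$, so $\cN$ is an instance of the set
considered in~\cite[\S9]{RRS}. When $J$ is integrable it is a smooth
submanifold of $\C\times H^s\times H^s$ near the origin, by
\cite[Lemma~5.14]{RRS}. The converse holds in the following strong form.

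\begin{corollary}\label{cor:question}
Near the origin $\cN$ is the graph of $(z,h)\mapsto G(z,\ell(z),h)$. If the
Nijenhuis tensor is nonzero at $0$, then $\cN$ is not a $C^1$ submanifold in
any neighborhood of the origin.
\end{corollary}

We prove Theorem~\ref{thm:node}~(i) in this section, except for the continuity,
and the rest in Section~\ref{sec:expansion}.

\para\label{elliptic}
We use three standard facts; see \cite[\S2.3 and Appendix~B]{MS}. They concern
the nonlinear Cauchy--Riemann equation and linear equations of Cauchy--Riemann
type, with data that may depend smoothly on a parameter in a Hilbert space.
\begin{description}
\item[(E1)]
If the data are smooth, a smooth family of solutions in $W^{1,4}$ is jointly
smooth in the interior. Bounds in $W^{1,4}$ on the derivatives in the parameter
give interior bounds on all mixed derivatives. (Differentiate the equation in
the parameter and bootstrap.)
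\item[(E2)]
On $J$-holomorphic maps the $C^0_{\rm loc}$ and $C^\infty_{\rm loc}$ topologies
agree. On a smaller domain the $C^k$ distance between two nearby solutions is
bounded by a constant times their $C^0$ distance.
\item[(E3)]
A $W^{1,4}$ solution of a homogeneous linear equation on a connected surface
vanishes if it vanishes on an open set or on a boundary circle. (In the second
case extend it by zero.)
\end{description}
\arap

\para\label{equation}
The vector field $X:=x\p_x-y\p_y$ is tangent to the fibers $N_z$. A small map
$v$ is $J$-holomorphic if and only if
\begin{equation}\label{eq:E}
E(v):=\bar Xv+q(v)\,\bar X\bar v=0,
\end{equation}
where the complex matrix $q$ is defined by
$q\,\bar\alpha=(1-Ji)^{-1}(1+Ji)\alpha$. We have $q(0)=0$. After cutting off we
may assume that $q$ is defined on $\C^\sm$, has compact support, and satisfies
$|q|\le1/2$.

For $z\ne0$ the coordinates $x=e^{-\tau+i\theta}$ identify $N_z$ with the
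cylinder $[0,T]\times S^1$, where $T=-\log|z|$, and
$\bar X=\frac12(-\p_\tau+i\p_\theta)$. Similarly $N_0\setminus0$ is a pair of
half cylinders. Using the cylindrical metric and the weight
$W:=(|x|+|y|)^{-1/2}$, define Banach spaces $\cX_z$ and $\cY_z$ by the norms
$$
\|v\|_{\cX_z}:=\sup|v|+\|W\,dv\|_{H^{r-1}},\qquad
\|g\|_{\cY_z}:=\|Wg\|_{H^{r-1}}.
$$
Elements of $\cX_0$ are required to be continuous at the node. They are of
class $W^{1,4}$ on each disk, because the Euclidean $L^4$ norm of $dv$ equals
the cylindrical $L^4$ norm of $W\,dv$. All derivatives of $\log W$ are bounded
uniformly in $z$, and
$$
|\p_\tau\log W|\le\tfrac12,\qquad \int W^{-2}\,d\tau\le2.
$$
\arap

\begin{lemma}\label{le:linear}
The operator $(\bar X,\Pi):\cX_z\to\cY_z\times\cH$ is an isomorphism. It and
its inverse are bounded uniformly in $z$. If $\Pi v=0$ and $v_0(\tau)$ denotes
the mean of $v$ over $\theta$, then
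\begin{equation}\label{eq:low}
\|v\|':=\sup_\tau|v_0(\tau)|+\|W\,dv\|_{L^2}\le c\,\|W\bar Xv\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
In Fourier modes the equation $\bar Xv=g$ reads $v_n'+nv_n=-2g_n$. For $n>0$
the value $v_n(0)$ is prescribed by $\Pi v$, and the solution satisfies
$$
|Wv_n|(\tau)\le e^{-(n-1/2)\tau}|Wv_n|(0)
+2\int_0^\tau e^{-(n-1/2)(\tau-\tau')}|Wg_n|(\tau')\,d\tau'.
$$
By Young's inequality
$n\|Wv_n\|_{L^2}\le c(n^{1/2}|v_n(0)|+\|Wg_n\|_{L^2})$. For $n<0$ integrate
from $\tau=T$ instead, or from $\tau=\infty$ if $z=0$. For $n=0$ we have
$\int|g_0|\,d\tau\le c\|Wg_0\|_{L^2}$, and $v_0$ is determined by $g_0$ and the
first component of $\Pi v$; for $z=0$ this uses continuity at the node. Summing
over $n$ gives~(\ref{eq:low}). Multiplying by $|n|^{r-1}$ before summing bounds
the $\theta$-derivatives up to order $r$, and the equation then bounds the
$\tau$-derivatives.
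\end{proof}

\para\label{sigma}
To vary $z\ne0$, fix a smooth function $\chi$ of $|y/x|$ which is $0$ for
$|y/x|\le1/2$ and $1$ for $|y/x|\ge2$. For small $\sigma\in\C$ define a
diffeomorphism
$$
\psi_\sigma:N_z\to N_{ze^\sigma},\qquad
\psi_\sigma(x,y):=(e^{\chi\sigma}x,e^{(1-\chi)\sigma}y).
$$
It preserves $x$ on the \jdef{collar} $|x|\ge1/2$ and $y$ on the collar
$|y|\ge1/2$, and we identify both collars with $\A:=\{1/2\le|x|\le1\}$. Put
$E_\sigma(v):=E(v\circ\psi_\sigma^{-1})\circ\psi_\sigma$. For $z=0$ put
$E_\sigma:=E$.

The coefficients of $\psi_\sigma^*\bar X$ have all derivatives bounded
uniformly in $z$. On each cylinder of length one, $H^r$ is a Banach algebra
acting on $H^{r-1}$, and the $H^r$ norm of $v$ there is at most
$c\|v\|_{\cX_z}$. Hence $(\sigma,v)\mapsto E_\sigma(v)\in\cY_z$ is smooth, and
each of its derivatives is bounded on bounded sets uniformly in $z$. Since
$dE(0)=\bar X$, Lemma~\ref{le:linear} and the implicit function theorem give
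constants $\eps_1,\delta_1>0$, independent of $z$, with the following property.
For $|\sigma|<\delta_1$ and $\|g\|+\|h\|<\delta_1$ the equations
$$
E_\sigma(v)=g,\qquad \Pi v=h,\qquad\|v\|_{\cX_z}<\eps_1
$$
have a unique solution $v=S_z(\sigma,g,h)$. Moreover
$\|v\|\le c(\|g\|+\|h\|)$, the operator $(dE_\sigma(v),\Pi)$ is invertible, and
each derivative of $S_z$ is bounded uniformly in $z$.
\arap

\begin{proof}[Proof of Theorem~\ref{thm:node}~(i).]
Let $\cU$ have radius $\delta<\delta_1$, so small that $v_{z,h}:=S_z(0,0,h)$
has norm less than $\min(\eps,\eps_1)/2$. Let $v$ be another solution with
$\sup|v|<\eps$ and $\Pi v=h$. It lies in $\cX_z$; for $z=0$ this holds because
it is smooth in the interior of each disk. The difference $u:=v-v_{z,h}$
satisfies $\Pi u=0$ and
$$
\bar Xu=-q(v)\bar X\bar u-\bigl(q(v)-q(v_{z,h})\bigr)\bar X\bar v_{z,h}.
$$
On each cylinder of length one we have $\|u\|_{L^4}\le c\|u\|'$, and the $L^4$
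norm of $W\,dv_{z,h}$ is bounded by its $H^1$ norm. So~(\ref{eq:low}) gives
$\|u\|'\le c(\eps+\delta)\|u\|'$, and $u=0$ when $\eps$ and $\delta$ are small.
\end{proof}

By uniqueness $v_{ze^\sigma,h}\circ\psi_\sigma=S_z(\sigma,0,h)$. Let $\cE$ be
the Fr\'echet space of $H^r$ maps $\D\to\C^\sm$ that are smooth in the
interior. By~(E1) the two branches $v^1,v^2$ of $v_{0,h}$ are smooth functions
of $h$ with values in $\cE$. We write $L_h:=dE(v_{0,h}):\cX_0\to\cY_0$, so that
$(L_h,\Pi)$ is invertible.

\section{Asymptotic expansions}\label{sec:expansion}

\para\label{algebra}
Let $\cA$ be the set of functions on $N\times\cU$ of the form
$F(x,y,\lambda,\mu,h)$ with $F$ smooth; we call $F$ a \jdef{lift}. This set is
closed under composition with smooth functions. We have
$$
x\p_x\lambda=\lambda+z/2,\qquad x\p_x\bar\lambda=\bar z/2,\qquad
x\p_x\mu=\mu,\qquad x\p_x\bar\mu=0.
$$
So the \jdef{logarithmic vector fields} $x\p_x$, $y\p_y$ and their conjugates
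preserve $\cA$. They map it to functions that are $O(|x|+|y|)$ near the origin.
In particular $E$ maps $\cA$ to $\cA$.
\arap

\para\label{branch}
{\it Expansion along the branches.}
For each $n$ consider the real homogeneous polynomials of degree $n$ in the
real and imaginary parts of $z$ and $\ell(z)$, as functions of $z$. Choose a
basis $\{p\}$ of this space and put $\deg p:=n$. By Taylor's theorem a function
$f(z,\ell(z),h)$, with $f$ smooth and Banach space valued, has an expansion
$\sum_pp(z)f_p(h)$ as $z\to0$. The coefficients do not depend on the choice
of~$f$. We say the function has \jdef{order} $\ge n$ if $f_p=0$ for
$\deg p<n$.

Where $x\ne0$ we have
\begin{equation}\label{eq:subst}
y=z/x,\qquad\lambda=z\log|x|,\qquad\mu=\ell(z)-z\log|x|.
\end{equation}
So $V\in\cA$ has an expansion $\sum_pp(z)V^1_p(x,h)$. Its part of degree $n$ is
the part of degree $n$ of the Taylor series of a lift in $(y,\lambda,\mu)$.
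Similarly there is an expansion $\sum_pp(z)V^2_p(y,h)$ where $y\ne0$. We say
that $V$ has order $\ge n$ if both expansions do.

Suppose $V\in\cA$ has infinite order. By Taylor's formula it lies in every
power of the ideal generated by $y,\lambda,\mu$ and their conjugates. The
logarithmic vector fields preserve this ideal, and its generators are
$O(|y|^{1/2})$. The same holds with $x$ in place of $y$. Hence every derivative
of $V$ in $h$ and along the logarithmic vector fields is $O(|z|^n)$ for every
$n$, locally uniformly on $N\times\cU$. In the same way a function
$f(z,\ell(z),h)$ of infinite order is smooth in $(z,h)$ and flat at $z=0$.
\arap

\para\label{formal}
{\it Expansion at the node.}
Write $L_x:=\log|x|$ and $L_y:=\log|y|$. A monomial
\begin{equation}\label{eq:monomial}
x^a\bar x^{a'}y^b\bar y^{b'}L_x^iL_y^j
\end{equation}
is a product of the functions $x,y,\lambda,\mu$ and their conjugates if and
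only if
\begin{equation}\label{eq:allowed}
i+j\le\min(a,b)+\min(a',b').
\end{equation}
Such a monomial is called \jdef{allowed}. Its \jdef{degree} is $a+a'+b+b'$ and
its \jdef{order} is $\min(a+a',b+b')$. The allowed monomials of order $\ge n$
span an ideal which is preserved by $\bar X$ and by conjugation.

The Taylor series at the origin of a lift of $V\in\cA$ gives a formal series
$\hat V$ of allowed monomials, whose coefficients are smooth in $h$. We may
compute it by expanding first in $(y,\lambda,\mu)$ and then in $x$. Thus, under
the invertible substitution $y=z/x$, $L_y=\log|z|-L_x$, the terms of $\hat V$
with $b+b'=n$ become the asymptotic expansion of
$\sum_{\deg p=n}p(z)V^1_p(x,h)$ as $x\to0$. This expansion may be
differentiated termwise. The same holds on the other branch. It follows that
$\hat V$ does not depend on the lift, and that
\begin{description}
\item[(a)] if $V$ has order $\ge n$, so does every monomial of $\hat V$;
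\item[(b)] if $\hat V=0$, then all $V^1_p$ and $V^2_p$ extend smoothly over the
origin and vanish there to infinite order.
\end{description}
The map $V\mapsto\hat V$ commutes with $E$. Call an allowed monomial
\jdef{exact} if $a'\ne b'$ or the inequality~(\ref{eq:allowed}) is strict.
\arap

\begin{lemma}\label{le:exact}
{\bf (i)} The operator $\bar X$ maps the span of the allowed monomials with
given $(a,a',b,b')$ onto the span of the exact ones.

\noindent{\bf (ii)} The product of an exact and an allowed monomial is exact.

\noindent{\bf (iii)} For $V\in\cA$ all monomials of $E(\hat V)$ are exact.
\end{lemma}

\begin{proof}
On these monomials $\bar X$ acts on the polynomial in $L_x,L_y$ by
$$
(a'-b')+\tfrac12(\p_{L_x}-\p_{L_y}).
$$
If $a'\ne b'$ this is invertible on the polynomials of degree $\le d$. If
$a'=b'$ it maps them onto the polynomials of degree $\le d-1$. This proves~(i).

The right hand side of~(\ref{eq:allowed}) is superadditive, so a strict
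inequality for one factor gives a strict inequality for the product. Suppose
that $a'\ne b'$ for the first factor and $a'=b'$ for the product. Then $a'-b'$
has opposite signs for the two factors. So $\min(a',b')$ is strictly
superadditive for this pair, and the product is again exact. This proves~(ii).
Part~(iii) follows from (i), (ii), and~(\ref{eq:E}).
\end{proof}

We need Borel's lemma with parameters. A map into a Fr\'echet space is called
smooth if it is smooth for each of an increasing sequence of defining
seminorms.

\begin{lemma}\label{le:borel}
Let $O$ be an open set in a separable Hilbert space and let $f_\gamma$, for
$\gamma\in\mathbb{N}^d$, be smooth maps from $O$ to a Fr\'echet space. There is
a smooth map on $\R^d\times O$ whose Taylor series along $0\times O$ is
$\sum t^\gamma f_\gamma$.
\end{lemma}

\begin{proof}
Fix $\gamma$. Cover $O$ by countably many balls whose doubles lie in $O$, such
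that on each double the derivatives of $f_\gamma$ of order $\le|\gamma|$ are
bounded in the $|\gamma|$th seminorm. Let $g_i$ be a radial cutoff function,
equal to one on the $i$th ball and supported in its double. Then
$\rho_{\gamma,i}:=g_i\prod_{l<i}(1-g_l)$ is a locally finite partition of unity
by functions with bounded derivatives. Let $\chi_0$ be a cutoff function equal
to one near $0\in\R^d$. The required map is
$$
\sum_\gamma\sum_i\chi_0(t/\eps_{\gamma,i})\,t^\gamma\rho_{\gamma,i}f_\gamma,
$$
where $\eps_{\gamma,i}$ is so small that the derivatives of the summand of
order $<|\gamma|$ are bounded by $2^{-|\gamma|-i}$ in the $|\gamma|$th
seminorm.
\end{proof}

\para\label{special}
Call $V$ \jdef{special} if
$$
V=F_0(x,y,\lambda,\mu,h)+f_1(z,\ell(z),h)(x)+f_2(z,\ell(z),h)(y)
$$
with smooth maps $F_0:\C^4\times\cU\to\C^\sm$ and
$f_1,f_2:\C^2\times\cU\to\cE$. A special function lies in $\cA$ and is
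continuous up to the boundary. By~(\ref{eq:subst}) its restriction to either
collar is a smooth function of $(z,\ell(z),h)$ with values in $H^r(\A)$. The
same then holds for $E(V)$, with values in $H^{r-1}(\A)$, and for $\Pi V$. The
coefficients of the expansions on the collars are the restrictions of those
in~\ref{branch}.
\arap

\begin{lemma}\label{le:approx}
There is a special function $V$ which equals $v_{0,h}$ on $N_0$ such that
$E(V)$ and $\Pi V-h$ have infinite order.
\end{lemma}

\begin{proof}
We construct special functions $V_n$ such that $E(V_n)$ and $\Pi V_n-h$ have
order $\ge n$. Start with $V_1:=v^1(x)+v^2(y)-v^1(0)$. Given $V_n$, we put
$V_{n+1}:=V_n+U_n'+U_n''$ with corrections of order $\ge n$ defined below.

\medskip\noindent{\bf Step 1.} {\it There is a special function $U'_n$ of order
$\ge n$ with $E(\hat V_n+\hat U_n')=0$.}

We first construct the formal series, by induction on the degree. Let
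$\hat Y$ be the sum of $\hat V_n$ and the terms found so far. Then $E(\hat Y)$
consists of exact monomials of order $\ge n$, by \ref{formal}~(a) and
Lemma~\ref{le:exact}~(iii). Let $e_d$ be its part of lowest degree $d$; as the
constant monomial is not exact, $d\ge1$. By Lemma~\ref{le:exact}~(i) there is a
combination $P_d$ of allowed monomials of degree $d$ and order $\ge n$ with
$\bar XP_d=-e_d$. Put $q_0:=q(v^1(0))$. Since $|q_0|<1$ we can solve
$U+q_0\bar U=P_d$, and $U$ is again such a combination, with coefficients
smooth in $h$. Now
$$
E(\hat Y+U)-E(\hat Y)=\bar XU+q(\hat Y+U)\bar X\bar U
+\bigl(q(\hat Y+U)-q(\hat Y)\bigr)\bar X\bar{\hat Y}
$$
equals $\bar XP_d$ plus terms of degree $>d$. So adding $U$ removes $e_d$.

Let $\omega:=(xy,x\bar y,\lambda,\mu)\in\C^4=\R^8$. An allowed monomial of
order $\ge n$ is an allowed monomial times $n$ factors, each of which is a
component of $\omega$ or of $\bar\omega$. So the series just constructed can be
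written as $\sum_{|\gamma|=n}\omega^\gamma\hat F_\gamma$ with allowed series
$\hat F_\gamma$. By Lemma~\ref{le:borel} each $\hat F_\gamma$ comes from a
smooth function $F_\gamma$ on $\C^4\times\cU$. Put
$U_n':=\sum_{|\gamma|=n}\omega^\gamma F_\gamma$.

\medskip\noindent{\bf Step 2.} {\it Construction of $U_n''$.}

Both $E(V_n+U_n')$ and $\Pi(V_n+U_n')-h$ have order $\ge n$. For $\deg p=n$ let
$e_p=(e^1_p,e^2_p)$ and $k_p\in\cH$ be their coefficients. By Step~1 and
\ref{formal}~(b) the functions $e^1_p,e^2_p$ are smooth in the open disk and
flat at the origin. Together with~\ref{special} this shows that $h\mapsto e_p$
is a smooth map into $\cY_0$. Let $u_p=(u_p^1,u_p^2)\in\cX_0$ solve
$$
L_hu_p=-e_p,\qquad\Pi u_p=-k_p.
$$
Dividing by $\bar x$ we see that $u^1_p\in W^{1,4}(\D)$ solves a linear
Cauchy--Riemann equation whose coefficients and right hand side
$-e^1_p/\bar x$ are smooth in the interior. By~(E1) it is a smooth function of
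$h$ with values in $\cE$, and so is $u^2_p$. Define
$$
U_n'':=\sum_{\deg p=n}p(z)\bigl(u^1_p(x)+u^2_p(y)-u^1_p(0)\bigr).
$$
As $u^1_p(0)=u^2_p(0)$, its coefficients of degree $n$ along the two branches
are $u^1_p$ and $u^2_p$. The functions $p$ are real and constant on the fibers.
So adding $U_n''$ changes the coefficient $e_p$ by $L_hu_p$ and the coefficient
$k_p$ by $\Pi u_p$. Hence $E(V_{n+1})$ and $\Pi V_{n+1}-h$ have order
$\ge n+1$.

\medskip\noindent{\bf Step 3.} {\it Summation.}

Apply Lemma~\ref{le:borel} to $\sum_nU_n'$, regarding $\omega$ as an
independent variable and $(x,y,\lambda,\mu,h)$ as the parameter. Apply it to
the two $\cE$-valued parts of $\sum_nU_n''$, regarding $z$ and $\ell(z)$ as
independent variables. Adding $V_1$ gives a special function $V$ such that
$V-V_n$ has order $\ge n$ for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:node}~(ii).]
Let $V$ be as in Lemma~\ref{le:approx} and put $R:=v_{z,h}-V$. This function
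vanishes for $z=0$ and is smooth for $z\ne0$. We prove that it is smooth on
$N\times\cU$, and that its restrictions to the collars are smooth functions of
$(z,h)$ with values in $H^r(\A)$. This implies~(ii) and the continuity in~(i).

Fix $h_0\in\cU$. The estimates below hold for $(z,h)$ near $(0,h_0)$ with
$z\ne0$, in a neighborhood which may depend on the exponent $n$ and on the
number of derivatives. By~\ref{algebra} the cylindrical derivatives of $V$ of
positive order are $O(|x|+|y|)$ away from the collars. By~\ref{special} and
dominated convergence, the norm of $V$ in $\cX_z$ therefore tends to
$\|v_{0,h_0}\|_{\cX_0}<\eps_1$ as $(z,h)\to(0,h_0)$. Put
$$
g(\sigma,h):=E(V)\circ\psi_\sigma\in\cY_z,\qquad
k(\sigma,h):=\Pi(V\circ\psi_\sigma)-h\in\cH.
$$
Derivatives in $\sigma$ are combinations of logarithmic derivatives with
bounded coefficients. Moreover $W\le|z|^{-1/4}$ and the cylinder has length
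$-\log|z|$. So by~\ref{branch} all derivatives of $g$ and $k$ at $\sigma=0$ are
$O(|z|^n)$ for every $n$. The uniqueness in~\ref{sigma} now gives, for $\sigma$
near $0$,
$$
R\circ\psi_\sigma=S_z(\sigma,0,h)-S_z(\sigma,g,h+k)
=-\int_0^1dS_z(\sigma,tg,h+tk)(0,g,k)\,dt.
$$
The derivatives of $S_z$ are bounded uniformly in $z$. Hence all derivatives of
$R\circ\psi_\sigma$ in $(\sigma,h)$, at $\sigma=0$, are $O(|z|^n)$ in $\cX_z$.
This proves the assertion on the collars.

Now consider cylinders of length one at a fixed positive distance from the
boundary. On them all mixed derivatives in $(\sigma,h,\tau,\theta)$ of
$S_z(\sigma,0,h)$ are bounded uniformly in $z$, by~(E1). Those of
$V\circ\psi_\sigma$ are bounded by~\ref{algebra}. The interpolation inequality
$\|u\|_{C^l}^2\le c\|u\|_{C^0}\|u\|_{C^{2l}}$ shows that all mixed derivatives
of $R\circ\psi_\sigma$ are $O(|z|^n)$. The variables $(\sigma,\tau,\theta)$ and
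$(\log x,\log y)$ are related by a change of coordinates with uniformly bounded
derivatives, and $|x|,|y|\ge|z|$. So all derivatives of $R$ in $(x,y,h)$ are
$O(|z|^n)$, and $R$ is smooth across $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:node}~(iii) and~(iv).]
Both sides of~(\ref{eq:jump}) transform as tangent vectors under a change of
coordinates in the target. So we may assume that $v_{0,h}$ maps the node to $0$
and $J(0)=i$. Write $dq(0)\alpha=q'(\alpha)+q''(\bar\alpha)$ with $q',q''$
complex linear. The definition of $q$ gives
$(d_\alpha J)\beta=2i(dq(0)\alpha)\bar\beta$ at the origin, and so
\begin{align*}
\Nij(\alpha,\beta)
&=(d_{i\alpha}J)\beta-i(d_\alpha J)\beta-(d_{i\beta}J)\alpha+i(d_\beta J)\alpha\\
&=4\bigl(q''(\bar\alpha)\bar\beta-q''(\bar\beta)\bar\alpha\bigr).
\end{align*}
The formal series of $v$ solves~(\ref{eq:E}). Its part of degree one is
$\alpha x+\beta y$. Its part $v_{(2)}$ of degree two is
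$u^2_z(0)L_x+u^1_z(0)L_y$ plus a quadratic polynomial in $x,\bar x,y,\bar y$,
and it satisfies
$$
\bar Xv_{(2)}=-\bigl(dq(0)(\alpha x+\beta y)\bigr)(\bar\alpha\bar x-\bar\beta\bar y).
$$
Comparing the terms in $xy$ and $\bar x\bar y$ gives
$\frac12(u^2_z(0)-u^1_z(0))=\frac14\bar z\,\Nij(\alpha,\beta)$, which
is~(\ref{eq:jump}).

By~(\ref{eq:subst}) the maps $\gamma\mapsto u^1_\gamma$ and
$\gamma\mapsto u^2_\gamma$ are the coefficients of $\ell(z)$ in the expansions
of $v_{z,h}$ along the branches. So $u:=(u^1_\gamma,u^2_\gamma)$ is of class
$H^r$ on each disk. Taking this coefficient in the equations $E(v)=0$,
$\Pi v=h$, and $\Pi^\perp v=G$, we find that $u$ solves the linearized equation
on each disk, with $\Pi u=0$ and $\Pi^\perp u=\p_\zeta G(0,0,h)\gamma$. If
$\Nij(\alpha,\beta)=0$ then $u\in\cX_0$ by~(\ref{eq:jump}), and $u=0$ because
$(L_h,\Pi)$ is invertible. If $\p_\zeta G(0,0,h)\gamma=0$ then $u$ vanishes on
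the boundary, so $u=0$ by~(E3), and $\Nij(\gamma\alpha,\beta)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:question}.]
The first assertion is Theorem~\ref{thm:node}~(i) and~(ii). Put
$g(z,h):=G(z,\ell(z),h)$. Since $g(z,0)=0$ we have
$g(z,h)=\p_hG(0,0,0)h+o(\|h\|)$ as $(z,h)\to0$. So $g$ is differentiable at the
origin. If $\cN$ were a $C^1$ submanifold, its tangent space at the origin
would be the graph of $dg(0)$, and $g$ would be $C^1$ near the origin by the
inverse function theorem.

Choose $\alpha_0,\beta_0$ with $\Nij(\alpha_0,\beta_0)\ne0$ at $0$, and let
$h:=t(0,\alpha_0x,\beta_0y)$. The branches of $v_{0,h}$ are $t\alpha_0x+O(t^2)$
and $t\beta_0y+O(t^2)$ in $\cE$. So the node is logarithmic for small $t\ne0$.
By Theorem~\ref{thm:node}~(iv) the function
$$
g(z,h)=g(0,h)+\p_\zeta G(0,0,h)\ell(z)+O(|z|)
$$
is then not Lipschitz in $z$. This is a contradiction.
\end{proof}

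\section{Hardy decompositions}\label{sec:hardy}

\para\label{DM}
We use the following results of Robbin and Salamon
\cite[Theorems A--C, 5.6, 6.5, 6.6, and \S12]{RS}. A stable marked nodal curve
of type $(\sg,\sn)$ with $\sk$ nodes is the central fiber of a holomorphic
unfolding $(P\to A,R_*,a_0)$ with these properties.
\begin{description}
\item[(DM1)]
Every isomorphism from a fiber of a holomorphic marked nodal family onto a
fiber $P_a$ extends to a unique germ of a holomorphic morphism.
\item[(DM2)]
There are coordinates $(z,t)\in\C^\sk\times\C^{3\sg-3+\sn-\sk}$ centered at
$a_0$ in which the $z_i$ are the smoothing parameters. The variations of $j$ in
the $t$-directions span a complement to the space of all $\bar\p Y$, where $Y$
is a vector field vanishing at the marked and nodal points.
\item[(DM3)]
Let $P,P'$ be two such families and $f_n:P_{a_n}\to P'_{a_n'}$ be isomorphisms
with $a_n\to a$ and $a_n'\to a'$. Then a subsequence consists of restrictions
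of the morphism that extends some isomorphism $P_a\to P'_{a'}$.
\end{description}
\arap

\para\label{slice}
A \jdef{slice} for a stable map $v$ is a compact submanifold $\Delta\subset M$
of codimension two, possibly with boundary, such that the following holds. The
map $v$ is transverse to $\Delta$ and misses $\p\Delta$, the set
$v^{-1}(\Delta)$ contains no marked or nodal point, and the domain becomes
stable when the points of $v^{-1}(\Delta)$ are marked.

Any two stable maps have a common slice. Indeed, on each nonconstant component
of either map choose three immersed points. Arrange that their images are
distinct and differ from the images of all special points and constant
components. Around each image take a small chart
$(\phi_1,\phi_2)\in\R^2\times\R^{2\sm-2}$ such that $\phi_1$ restricts to a
local diffeomorphism on the chosen branch. By Sard's theorem there is a small
$\vartheta\in\R^2$ which is a regular value of the compositions of $\phi_1$
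with both maps. Its preimages are countable, so the boundary of
$\{\phi_1=\vartheta,\,|\phi_2|\le\varrho\}$ misses both maps for most
$\varrho$. Let $\Delta$ be the union of these disks.
\arap

\begin{lemma}\label{le:stabilize}
Let $(Q'\to B',S'_*,H',b')$ be a continuous unfolding and $\Delta$ be a slice
for its central fiber. Near $b'$ it is a slice for every fiber, and
$H'^{-1}(\Delta)$ is a union of disjoint continuous sections. Mark these
sections. Then every isomorphism from the central fiber onto a fiber of a
family $P$ as in~\ref{DM} extends to a unique germ of a continuous morphism
$(a:B'\to A,\ \Psi:Q'\to P)$ of marked families, and $\Psi$ induces a
homeomorphism $Q'\to a^*P$. If the unfolding is $\ell$-smooth, then $a$ is
admissible and this homeomorphism is an isomorphism of differential spaces.
\end{lemma}

\begin{proof}
The sections exist by~(E2) and transversality. In the $\ell$-smooth case $H'$
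is locally a smooth function of a fiber coordinate and of finitely many
admissible functions on $B'$. So the sections are admissible, by the implicit
function theorem.

Write $Q'=f'^*P'$ with $P'\to A'$ holomorphic. The sections lift $f'$ to a map
into a fiber power of $P'$ over $A'$, near a tuple of distinct smooth unmarked
points. There the fiber power is a complex manifold $A''$ which submerses onto
$A'$. The pullback $P''$ of $P'$ to $A''$, with its tautological sections, is a
holomorphic marked nodal family. By~(DM1) it has a holomorphic morphism to $P$,
and this identifies $P''$ biholomorphically with the pullback of $P$. Composing
gives $(a,\Psi)$, and the assertions about admissibility follow
from~\ref{ell}.

If $(a_1,\Psi_1)$ and $(a_2,\Psi_2)$ are two extensions, the isomorphisms
$\Psi_2\circ\Psi_1^{-1}:P_{a_1(b)}\to P_{a_2(b)}$ tend uniformly to the
identity as $b\to b'$. By~(DM3) and~(DM1) they equal the identity for $b$
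near~$b'$.
\end{proof}

\para\label{Z}
Fix a stable map and a slice $\Delta$ which it meets in $\sL$ points. Let
$(P\to A,R_*,T_*,a_0)$ be the unfolding~\ref{DM} of the stabilized domain,
where $T_1,\dots,T_\sL$ are the additional sections. Thus $t\in\C^\se$ with
$\se:=3\sg-3+\sn+\sL-\sk$. The stable map becomes a map $u_0:P_{a_0}\to M$.

Let $\cZ$ be the set of pairs $(a,u)$ such that $u:P_a\to M$ is
$J$-holomorphic, $\Delta$ is a slice for $u$ (with marked points $R_*$), and
$u^{-1}(\Delta)=T_*\cap P_a$. Topologize $\cZ$ by the Hausdorff distance
between graphs. It carries a tautological continuous family of stable maps. A
morphism of families preserves the preimage of $\Delta$. So
Lemma~\ref{le:stabilize} shows that this family has the universal property for
continuous unfoldings at every point of $\cZ$, the classifying map being
$b\mapsto(a(b),H'\circ\Psi_b^{-1})$.
\arap

\para\label{hardy}
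Choose nodal coordinates $x_i,y_i$ on disjoint regions $|x_i|,|y_i|<3$ that
miss the marked points, and rescale $z_i$ so that $x_iy_i=z_i$. Choose charts
on $M$ centered at the images of the nodes, in which $J(0)=i$. We may take the
regions so small that Theorem~\ref{thm:node} applies to $u_0$ on the
\jdef{necks} $P_i':=\{|x_i|,|y_i|\le1\}$, and also, after rescaling, on the
\jdef{large necks} $\{|x_i|,|y_i|\le2\}$. Let $P''$ be the closure of the
complement of the necks. As in~\cite[\S5]{RRS}, shrink $A$ and choose a smooth
trivialization $\rho_a:P''_a\to\Omega:=P''_{a_0}$ which preserves the marked
points and, near the boundary, the coordinates $x_i$ and $y_i$. It gives a
smooth family of complex structures $j(z,t)$ on $\Omega$, constant near
$\p\Omega$.

Let $\cW$ be a small neighborhood of $u_0|\Omega$ in the Hilbert manifold of
all $w\in H^r(\Omega,M)$ which send the $\sL$ additional marked points to
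$\Delta$. Let $\Pi_iw$ and $\Pi_i^\perp w$ be formed from the values of $w$ on
the boundary of the $i$th neck, and let $G_i$ be the map of
Theorem~\ref{thm:node} for this neck. Define
\begin{equation}\label{eq:F}
\cF(z,\zeta,t,w):=\Bigl(\bar\p_{j(z,t),J}(w),\
\bigl(\Pi_i^\perp w-G_i(z_i,\zeta_i,\Pi_iw)\bigr)_{i=1,\dots,\sk}\Bigr).
\end{equation}
After trivializing the bundle of $(0,1)$-forms of class $H^{r-1}$, this is a
smooth map into a Hilbert space. Write $\ell(z):=(\ell(z_i))_i$.

The map $(a,u)\mapsto(a,u\circ\rho_a^{-1})$ is a homeomorphism from a
neighborhood of $(a_0,u_0)$ in $\cZ$ onto a neighborhood of the base point in
the set
\begin{equation}\label{eq:zero}
\{(z,t,w)\,|\,\cF(z,\ell(z),t,w)=0\}.
\end{equation}
Indeed, it is continuous by~(E2) and takes values in this set by the uniqueness
in Theorem~\ref{thm:node}~(i). Conversely, a point of~(\ref{eq:zero}) extends
over the necks by the maps $v_{z_i,\Pi_iw}$, and the extension depends
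continuously on the point. It is of class $W^{1,4}$, hence smooth and
$J$-holomorphic. It lies in $\cZ$ because being a slice is an open condition.
\arap

\begin{lemma}\label{le:fredholm}
Let $\cL$ be the derivative of $\cF$ in $(t,w)$ at a point $(a,u)$
of~(\ref{eq:zero}). Then $\cL$ is Fredholm, and if it is onto then $u$ is
regular. At $(a_0,u_0)$ the converse holds, and the index is
$2(\sm-3)(1-\sg)+2\langle c_1(TM),\sd\rangle+2\sn-2\sk$.
\end{lemma}

\begin{proof}
Let $\cX$ be the space of $W^{1,4}$ vector fields along $u$ which are
continuous at the nodes and tangent to $\Delta$ at the points $T_*$. Let $\cY$
be the space of $(0,1)$-forms of class $L^4$. Consider the Fredholm operator
$$
\cD:\C^\se\times\cX\to\cY,\qquad
\cD(\hat t,\hat u):=D_u\hat u+\tfrac12J\,du\circ(\p_tj\,\hat t),
$$
whose last term is supported in $\Omega$. We show that $\cL$ and $\cD$ have
isomorphic kernels and cokernels.

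Let $\cY''\subset\cY$ consist of the forms which are $H^{r-1}$ on $\Omega$ and
zero on the necks. The second component of $\cL$ is onto, by the trace theorem.
Its kernel consists of the pairs $(\hat t,\hat w)$ such that $\hat w$ extends
continuously over the necks as a solution of the linearized equation. This
kernel is $\cD^{-1}(\cY'')$. The only point to check is that a solution of
$\cD(\hat t,\hat u)\in\cY''$ is of class $H^r$ on both sides of $\p\Omega$.
Near $\p\Omega$ the tangential derivatives of $\hat u$ up to order $r-1$ lie in
$H^1$, by the elliptic estimate for difference quotients, and the equation then
gives the normal derivatives on each side. So $\ker\cL\cong\ker\cD$, and the
cokernel of $\cL$ is $\cY''/(\cY''\cap\im\cD)$. A form which annihilates
$\cY''+\im\cD$ solves the adjoint equation away from finitely many points and
vanishes on $\Omega$. It is zero by~(E3). As the sum is closed,
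$\cY''+\im\cD=\cY$, and the cokernels agree.

If $\cD$ is onto then $u$ is regular by definition. Conversely, let $u=u_0$ and
consider a form $D_u\hat u+du\cdot\eta$. We use the identity
$D_u(du\cdot Y)=du\cdot\bar\p Y$. By transversality there is a vector field
$Y$, vanishing at the nodal points, such that $\hat u-du\cdot Y\in\cX$.
By~(DM2) we can write $\eta+\bar\p Y=\frac12j\,\p_tj\,\hat t+\bar\p Y'$ with
$Y'$ vanishing at all marked and nodal points. Then
$$
D_u\hat u+du\cdot\eta=\cD\bigl(\hat t,\hat u-du\cdot Y+du\cdot Y'\bigr).
$$
So regularity implies that $\cD$ is onto. By the Riemann--Roch theorem the
index is $2\sm(1-\sg)+2\langle c_1(TM),\sd\rangle-2\sL+2\se$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:exists}.]
Continue the notation of Section~\ref{sec:hardy}. Let $K$ be the kernel of
$\cL$ at the base point and $C$ be a complement to its image. Choose a smooth
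map $\xi$ from a neighborhood of the base point in $\C^\se\times H^r(\Omega,M)$
to $K$, which vanishes at the base point and whose derivative there is the
identity on $K$. By the implicit function theorem the equations
\begin{equation}\label{eq:Xi}
\cF(z,\zeta,t,w)\in C,\qquad\xi(t,w)=\xi
\end{equation}
have a unique solution $(t,w)=\Xi(z,\zeta,\xi)$ near the base point, and $\Xi$
is smooth. Define
$$
\kappa(z,\xi):=\cF\bigl(z,\ell(z),\Xi(z,\ell(z),\xi)\bigr),\qquad
B:=\kappa^{-1}(0).
$$
By~\ref{hardy} the space $B$ is homeomorphic to an open neighborhood of
$(a_0,u_0)$ in $\cZ$. Let $(Q\to B,S_*,H)$ be the tautological family. The map
$f=(z,t):B\to A$ is admissible.

We prove that $H$ is admissible. Let $\Omega_0$ be a closed disk in the
interior of $\Omega$. The linearized Cauchy--Riemann operator on a disk is
onto. So the pairs $(a,w)\in A\times H^r(\Omega_0,M)$ with
$\bar\p_{j(a),J}(w)=0$ form a Hilbert submanifold which submerses onto $A$, and
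there are smooth local retractions onto it which preserve $a$. Compose
$\Xi|\Omega_0$ with such a retraction. The result is a family of solutions
which depends smoothly on $(z,\zeta,\xi)$ and agrees with $H$ over $B$.
By~(E1), $H$ is admissible in the interior of $\Omega$. The boundary of a large
neck lies in this interior. So the value $h^+$ of $\Pi$ on a large neck is
locally a smooth function of $(z,\ell(z),\xi)$. By Theorem~\ref{thm:node}, on
the interior of the large neck
\begin{equation}\label{eq:neck}
H=F\bigl(x',y',y'\ell(x'),x'\ell(y'),h^+\bigr),\qquad
x':=x_i/2,\quad y':=y_i/2.
\end{equation}
This is admissible by~(\ref{eq:ell}). Thus the family is $\ell$-smooth.

By~\ref{Z} it has the universal property for continuous unfoldings at every
point. Suppose the unfolding in Lemma~\ref{le:stabilize} is $\ell$-smooth. Then
$a=(z,t)$ is admissible, so $z$, $\ell(z)$, and $t$ are admissible functions on
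$B'$. By~\ref{diffspace} the map
$b\mapsto H'\circ\Psi_b^{-1}\circ\rho_{a(b)}^{-1}\in H^r(\Omega,M)$ is locally
a smooth function of finitely many admissible functions. Hence $\xi$ is
admissible on $B'$. This shows that the classifying map $B'\to B$ is
admissible, and so is the map $Q'\to Q\subset B\times P$. We have proved~(i)
and~(ii); the dimension formula is in Lemma~\ref{le:fredholm}.

By the same lemma $C=0$ if and only if $u_0$ is regular. In this case $\cL$ is
onto at nearby points, so the nearby fibers are regular, and $B$ is open in
$\C^\sk_\ell\times K$. By~(\ref{eq:ell}) the coordinates described before
Theorem~\ref{thm:C1} make $Q$ an $\ell$-manifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}.]
Countably many families $P\to A$ as in~\ref{DM} contain all stable curves of
genus $\sg$ with any number of marked points. For each of them the pairs
$(a,u)$, where $u:P_a\to M$ is $J$-holomorphic, form a separable metric space.
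Retain only the first $\sn$ marked points. The pairs which are then isomorphic
to a fiber of a given unfolding from Theorem~\ref{thm:exists} form an open set,
by universality. Every stable map occurs among these pairs. By Lindel\"of's
theorem countably many unfoldings contain all stable maps of a given type.

Now let $f_n:Q_{b_n}\to Q_{b_n'}$ be fiber isomorphisms with $b_n\to b$ and
$b_n'\to b'$. Choose a common slice $\Delta$ for the fibers over $b$ and $b'$,
and apply Lemma~\ref{le:stabilize} at both points. Each $f_n$ preserves the
preimage of $\Delta$. After passing to a subsequence and relabeling, it is an
isomorphism of the stabilized curves. By~(DM3) a further subsequence converges
uniformly to an isomorphism $f_\infty:Q_b\to Q_{b'}$, and $H\circ f_\infty=H$
by continuity. Pull the family back to $\mathbb{N}\cup\{\infty\}$ along
$n\mapsto b_n$. The $f_n$ then form a continuous morphism extending $f_\infty$.
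By the uniqueness in Definition~\ref{def:univ}, for large $n$ the map $f_n$ is
the restriction of the local isomorphism of the universal family which extends
$f_\infty$. Thus $f_n\to f_\infty$ in $\Gamma$.
\end{proof}

Corollary~\ref{cor:orbifold} follows from Theorems~\ref{thm:exists}
and~\ref{thm:proper}.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}.]
Rescaling $x$ and $y$ does not affect the assertions, by~(\ref{eq:ell}). So we
may assume that the coordinates are defined for $|x|,|y|<3$ and that
Theorem~\ref{thm:node} applies. Then $H$ equals $v_{z(b),h(b)}$ on the neck,
where $h(b)$ is continuous by~(E2). By~(\ref{eq:jump}) there is a
$c_0\in(0,1/2)$ such that $\gamma\mapsto u^2_\gamma(c_0)-u^1_\gamma(c_0)$ is
injective for $h=h(b_0)$. Put $c_0':=2$. Let $\Theta(b)$ be the value of $H_b$
at the point $y=c_0$ minus its value at the point $x=c_0$. By
Theorem~\ref{thm:node}~(ii) and~(\ref{eq:subst}), $\Theta$ is a smooth function
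of $(z,\ell(z),h)$, and its derivative in the second argument at the base point
is the injective map above. By the implicit function theorem there is a smooth
map $\Lambda$ with
$$
\ell(z(b))=\Lambda\bigl(z(b),h(b),\Theta(b)\bigr)
$$
for $b$ near $b_0$. With~\ref{diffspace} this proves~(i). With~(E2) it gives
$$
|\ell(z(b))|\le c\,|z(b)|+c\,\sup\nolimits_Z\mathrm{dist}(H_b,H_{b_0}).
$$
This proves~(ii), because $|z|=o(|\ell(z)|)$.

We prove~(iii). Suppose that $z(b)\ne0$ for points $b$ arbitrarily near $b_0$.
For fixed $\varrho>0$ let $m_b(\varrho)$ be the mean value of $H$ over the
circle $|x|=\varrho|z|^{1/2}$ in $N_{z(b)}$. The mean value of a polynomial of
degree two in $x,\bar x,y,\bar y$ is a linear combination of $1$, $\varrho^2$,
and $\varrho^{-2}$. So the hypothesis gives
$$
m_b(\varrho)=A_0+A_1\varrho^2+A_2\varrho^{-2}+o(|z|)\qquad(b\to b_0),
$$
with vectors $A_i$ that depend on $b$ but not on $\varrho$. On the other hand,
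on this circle $\lambda=\frac12\ell(z)+z\log\varrho$ and
$\mu=\frac12\ell(z)-z\log\varrho$. Taylor's formula for $F$
and~(\ref{eq:jump}) give
$$
m_b(\varrho)=A_0'+A_1'\varrho^2+A_2'\varrho^{-2}
+\tfrac12\Nij(z\alpha,\beta)\log\varrho+o(|z|).
$$
Take a linear combination of the values at four points $\varrho$ which
annihilates $1,\varrho^2,\varrho^{-2}$ but not $\log\varrho$. It follows that
$|z|\,|\Nij(\alpha,\beta)|=o(|z|)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C1}.]
That (ii) implies (iii) is clear. If the $i$th node of some fiber is
logarithmic, vary $z_i$ alone and apply Theorem~\ref{thm:optimal}~(ii). This
shows that $H$ is not Lipschitz, so (iii) implies~(i).

Assume~(i). For an admissible function $g(z,\ell(z),\xi)$, call the restriction
of $\p_{\zeta_i}g$ to $\{z_i=0\}$ its $i$th \jdef{residue}. It is the
coefficient of $\ell(z_i)$ in the expansion in $z_i$, so it depends only on the
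function. If all residues vanish, the function is $C^1$. Indeed, then
$\p_{\zeta_i}g=O(|\ell(z_i)|)$ while $d\ell(z_i)=O(|\log|z_i||)$, so the
gradient extends continuously across $\{z_i=0\}$.

By Theorem~\ref{thm:node}~(iv) we have $\p_{\zeta_i}\cF=0$ at all points of $B$
with $z_i=0$. Differentiating~(\ref{eq:Xi}) gives $\p_{\zeta_i}\Xi=0$ at these
points. So $t$, $H|\Omega$, and $h^+$ have no residues. In~(\ref{eq:neck}) the
only remaining residues are those along $y'=0$ and $x'=0$, namely
$\gamma\mapsto u^1_{x'\gamma}(x')$ and $\gamma\mapsto u^2_{y'\gamma}(y')$. They
vanish by Theorem~\ref{thm:node}~(iv). Thus $f$ and $H$ are $C^1$.
\end{proof}

\section{Concluding remarks}

If $J$ is integrable near the images of the nodes, we can take $q=0$ in
Section~\ref{sec:node}. Then $F$ and $G$ do not involve $\lambda$, $\mu$, or
$\zeta$, and for a regular stable map the construction gives an unfolding which
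is smooth in the ordinary sense. Theorem~\ref{thm:C1} decides when the
universal unfolding of a given regular stable map is $C^1$. We have not found a
geometric criterion for it to be $C^k$ when $k\ge2$. The higher logarithmic
coefficients can be computed from Lemma~\ref{le:approx}, and it would be
interesting to interpret them.

Theorem~\ref{thm:optimal} is consistent with the smooth structures
of~\cite{FOOO,HWZ}. In those structures $z$ vanishes to infinite order along
the nodal strata, so $\ell(z)$ is smooth as well.

We have treated closed curves only. It is natural to expect a similar theorem
for curves with totally real boundary conditions, with additional resonances
coming from the boundary, but we have not proved this.

\end{document}
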